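\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Poiss}{Poiss}
\DeclareMathOperator{\dvt}{d_{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\title{Limit profile for random transpositions\\ with an arbitrary left hand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
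The random transposition shuffle exchanges two cards, one chosen uniformly by each hand. We remove the assumption on the left hand. For every sequence of $t\gg n$ left-hand choices, the distance to uniformity is, up to $o(1)$, the distance between two Poisson--Gaussian laws whose three parameters are read off the motion of a single card. We also approximate the law of the deck itself. Averaging over a uniform left hand gives back Teyssier's Poisson profile, and revealing that hand turns it into a Gumbel profile.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $U_n$ be the uniform law on the group $\Sn$ of permutations of $[n]=\{1,\dots,n\}$. Given a sequence $L\in[n]^t$ and independent uniform elements $R_1,\dots,R_t$ of $[n]$, let $\mu_L$ be the law of
\[
X=(L_t\,R_t)\cdots(L_1\,R_1),
\]
where $(x\,x)$ is the identity. At time $s$ the left hand \emph{visits} the position $L_s$ and the right hand picks $R_s$. The card which starts at $x$ ends at $X(x)$. When $L$ is uniformly random, the average $\bbE\mu_L$ is the law of the random transposition shuffle, and Teyssier \cite{T20} proved that for $c\in\bbR$,
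\begin{equation}\label{eq:T}
\dvt(\bbE\mu_L,U_n)\xrightarrow[n\to\infty]{}\dvt\left(\Poiss(1+e^{-2c}),\Poiss(1)\right)
\quad\text{at time } t=\left\lfloor \tfrac12 n\log n+cn\right\rfloor .
\end{equation}

We compute the distance for every single $L$. Let $N$ be the set of positions which are never visited, $u=|N|$, and $I_N$ the diagonal matrix of the indicator of $N$. Let $K(x,y)=\bbP(X(x)=y)$ be the transition matrix of one card, and $\Pi$ the orthogonal projection of $\bbR^n$ on the vectors of sum zero. We set
\[
\theta=\left(1-\tfrac1n\right)^t,\qquad B=n\,\Pi(K-\theta I_N)\Pi,
\]
\[
a=\frac un,\qquad b=u\theta,\qquad v=\frac1n\sum_{x,y}B(x,y)^2 .
\]
Thus $b$ is the mean number of untouched cards, and $v$ measures the remaining one-card bias. Finally, let
\[
\Psi(a,b,v)=\dvt\Bigl(\Poiss(a+b)\otimes\cN(\sqrt v,1),\ \Poiss(a)\otimes\cN(0,1)\Bigr).
\]

\begin{thm}\label{thm:dist}
Let $t=t(n)$ satisfy $t/n\to\infty$. Then
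\[
\max_{L\in[n]^t}\bigl|\dvt(\mu_L,U_n)-\Psi(a,b,v)\bigr|\xrightarrow[n\to\infty]{}0 .
\]
\end{thm}

The sign of $X$ gives $\dvt(\mu_L,U_n)\ge\frac12(1-2/n)^t$. So, with no hypothesis left, \emph{the distance tends to $0$ if and only if $t/n\to\infty$, $b\to0$ and $v\to0$}.

When $b+v\to\infty$, Theorem \ref{thm:dist} says that the distance tends to $1$. In the opposite case we find the law itself. For $\sigma\in\Sn$, let $\Fix_N(\sigma)$ be its number of fixed points in $N$, and $Y(\sigma)=\sum_xB(x,\sigma(x))$.

\begin{thm}\label{thm:law}
Let $L=L(n)$ be such that $t/n\to\infty$ and $b,v$ are bounded. Then
\[
\frac1{n!}\sum_{\sigma\in\Sn}\Bigl|\,n!\,\mu_L(\sigma)-e^{-b}(1+n\theta)^{\Fix_N(\sigma)}\,e^{Y(\sigma)-v/2}\Bigr|\xrightarrow[n\to\infty]{}0 .
\]
\end{thm}

This approximation can be averaged over any random $L$, independent of the right hand, for which $b$ and $v$ are tight. The first corollary is \eqref{eq:T} when $k=0$. When $k=t$, it gives the Gumbel profile $1-\exp(-e^{-2c})$.

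\begin{corollary}\label{cor:watch}\textbf{(Watching the left hand)}
Let $L$ be uniformly random, $t=\lfloor\frac12n\log n+cn\rfloor$, and $k\le t$ with $k/n\to\gamma\in[0,\infty]$. Then, in probability,
\[
\dvt\bigl(\bbE[\mu_L\mid L_1,\dots,L_k],U_n\bigr)\longrightarrow\dvt\left(\Poiss(e^{-\gamma}+e^{-2c}),\Poiss(e^{-\gamma})\right).
\]
\end{corollary}

The Poisson profile is also the exact worst case over all left hands.

\begin{corollary}\label{cor:worst}\textbf{(The slowest left hand)}
For $t=\lfloor n\log n+cn\rfloor$,
\[
\max_{L\in[n]^t}\dvt(\mu_L,U_n)\longrightarrow\dvt\left(\Poiss(1+e^{-c}),\Poiss(1)\right).
\]
\end{corollary}

The Poisson and Gaussian parts of $\Psi$ can be present together.

\begin{corollary}\label{cor:mixed}\textbf{(A mixed profile)}
If $L_s=\min(s,n-\lfloor\sqrt n\rfloor)$ and $t=\lfloor\frac12n\log n+cn\rfloor$, then
\[
\dvt(\mu_L,U_n)\longrightarrow\Psi\Bigl(0,\ e^{-c},\ \frac{e^2-7}{4}\,e^{-2c}\Bigr).
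\]
\end{corollary}

We do not determine the distance when $t/n$ stays bounded, and we give no rate of convergence.

\subsection{Links with previous results and idea of the proof}

\paragraph{Links with previous results}
The cutoff for random transpositions goes back to Diaconis and Shahshahani \cite{DS}. The profile \eqref{eq:T} was extended to $k$-cycles by Nestoridi and Olesker-Taylor \cite{NO}, and to conjugacy classes with a macroscopic number of fixed points by Teyssier \cite{T26}. Jain and Sawhney \cite{JS} strengthened \eqref{eq:T} to an approximation of the law. A constant $L$ gives the star transposition shuffle, whose profile was found by Nestoridi \cite{N} and whose law was approximated by Jain and Nestoridi \cite{JN}.

For general $L$, the process is the \emph{semi-random transposition shuffle} of Mossel, Peres and Sinclair \cite{MPS}. They proved that it always mixes in $O(n\log n)$ steps, and that this order is right when $L_s=s\bmod n$. Ganapathy \cite{G} and Saloff-Coste and Z\'u\~niga \cite{SZ} lowered the general bound to $n\log n+O(n)$. Pymar \cite{P} asked for a general way to pass from the mixing of some cards to that of the deck. To our knowledge, no published result gives matching bounds, or a profile, for general $L$.

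We borrow several ideas. Inclusion--exclusion over the untouched cards comes from \cite{JS}, and grouping representations by their first row from \cite{DS,T20}. The renewal description of one card appears in \cite{MPS} for the cyclic sequence, and our lower bound follows Wilson's method \cite{W}. Harmonic functions on tuples, and the identification of a Gaussian likelihood ratio from a matching $L^2$ bound, are also used by Jiang \cite{J} for the Rudvalis shuffle. Lemma \ref{lem:decouple} is a Mayer-type expansion.

\paragraph{Organisation of the article}
Section \ref{sec:one} studies one card. Section \ref{sec:group} contains the representation theory that we need and a counting lemma for products of transpositions. The theorems are proved in Section \ref{sec:proof} and the corollaries in Section \ref{sec:cor}.

We write $\tau=t/n$, so that $\theta\le e^{-\tau}$. The Euclidean norm of a vector or a matrix is $\|\cdot\|$, and $\|\cdot\|_p$ is the norm of $L^p(U_n)$. The positive constants $C,c_0$ may change from line to line, and $n$ is large.

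\paragraph{Idea of the proof}
The measure $\mu_L$ is not a class function, so characters do not describe it. Moreover, the untouched cards can make its $L^2$ norm diverge inside the cutoff window. We therefore restrict it to an event on which all cards are touched, and expand the resulting density as $f=\sum_jf_j$, where $f_j$ comes from the partitions with first row $n-j$.

On these representations the shuffle acts as a system of $j$ almost independent particles, which we call strands. Each strand which departs from independence costs a positive power of $\theta$. The independent strands produce the elementary symmetric polynomials $e_j$ of the numbers $B(x,\sigma(x))$, so that
\[
f\approx e^{-b}\sum_je_j=e^{-b}\prod_x\bigl(1+B(x,\sigma(x))\bigr)\approx e^{-b}e^{Y-v/2}.
\]
Putting back the untouched cards gives the factor $(1+n\theta)^{\Fix_N}$.

\section{The motion of one card}\label{sec:one}

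\subsection{Free strands}

A \emph{free strand} is the Markov chain on $[n]$ which, at time $s$, jumps to a uniform position other than $L_s$ if it is at $L_s$, and otherwise does not move. Let $M$ be its transition matrix from time $0$ to time $t$, and $Q=M-I_N$. The rows of $Q$ indexed by $N$ vanish. Let $K_s$ be the transition matrix of one card at step $s$.

\begin{lemma}\label{lem:one}
The following hold for all $t$ and $L$.
\begin{enumerate}
\item[(i)] For $x\notin N$, $(n-1)Q(x,y)$ is the mean number of jumps that a free strand started at $x$ makes after the last visit to $y$ (all jumps count if $y\in N$). The mean total number of jumps is at most $C(1+\tau)$.
\item[(ii)] We have $B=n\theta\,\Pi Q\Pi$, $\max|B|\le C(1+\tau)\theta$, and $K(x,y)\le C/n+\theta I_N(x,y)$.
\item[(iii)] If $g\in\bbR^n$ has sum zero, so has $K_sg$, and
$\|K_sg\|^2=(1-\frac1n)^2\bigl(\|g\|^2-\frac n{n-1}g(L_s)^2\bigr)$.
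\end{enumerate}
\end{lemma}

\begin{proof}
The strand ends at $y$ if and only if one of the jumps in (i) lands on $y$. At most one does, and each does with conditional probability $1/(n-1)$. Within a window of $\ell\le n$ consecutive times, a jump is followed by another one with conditional probability at most $\ell/n$. Using windows of length $\lfloor n/2\rfloor$, we get (i).

The matrix $K_s$ is $1-\frac1n$ times the one-step matrix of the free strand, plus $\frac1n\one_{y=L_s}$. So $K-\theta M$ is a non-negative matrix with equal rows. Its entries are at most $1/n$ because $K$ is doubly stochastic. With (i), this gives (ii).

For (iii), $K_sg$ vanishes at $L_s$ and equals $(1-\frac1n)(g+\frac{g(L_s)}{n-1})$ elsewhere.
\end{proof}

\subsection{Positions visited only once}

Let $N_1$ be the set of positions visited exactly once.

\begin{lemma}\label{lem:once}
If $\tau\ge1$, then $|N_1|\le C\tau(1+\sqrt{nv}/\theta)$.
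\end{lemma}

\begin{proof}
Some window of at most $n/4$ consecutive times contains at least $|N_1|/(6\tau)$ visits to $N_1$. Form four successive groups of $m=\lfloor|N_1|/(24\tau)\rfloor$ of these visits, and take positions $x,y,x',y'$ from the first, second, third and fourth group.

By Lemma \ref{lem:one}, $(n-1)(Q(\cdot,y)-Q(\cdot,y'))$ is the mean number of jumps after the visit to $y$ and up to the visit to $y'$. From $x'$ it is at least $1$. From $x$ it is at most $\sum_{i\ge1}4^{-i}=1/3$. Hence
\[
|B(x,y)-B(x,y')-B(x',y)+B(x',y')|\ge2\theta/3,
\]
and the squares of these four entries add up to at least $\theta^2/9$. There are $m^2$ disjoint such rectangles, so $nv\ge m^2\theta^2/9$.
\end{proof}

\subsection{Free strands which avoid each other}

From now on $\tau\to\infty$, we fix $\kappa=1/20$ and $\delta=10^{-5}$, and $\Lambda$ stands for $C\theta^{-1/16}$. In particular $\tau^2e^{\kappa\tau}\le\Lambda$.

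Put $\psi(s)=e^{\kappa(t-s)/n}$. If a free strand jumps at time $s$, let $s'$ be the time of the next visit to the position where it lands, with $\psi(s')=0$ if there is none. Different positions are visited at different times, so
\begin{equation}\label{eq:drift}
\bbE\,\psi(s')\le\frac{\psi(s)}{n-1}\sum_{i=1}^{n-1}e^{-\kappa i/n}\le\Bigl(1-\frac\kappa4\Bigr)\psi(s).
\end{equation}
Two strands \emph{meet} if they are at the same position at the same time.

\begin{lemma}\label{lem:decouple}\textbf{(Decoupling lemma)}
Let $1\le j\le\delta n$, $J\subset[j]$ and $W\subset[n]$. Let $\mathcal A$ be a set of paths containing all those which avoid $W$. For injective $x,z\in[n]^J$, let $\mathcal K(x,z)$ be the probability that independent free strands started at $x$ end at $z$, have their paths in $\mathcal A$, and never meet. Set $\mathcal K(x,z)=0$ if some $x_i$ is in $N$. Then
\[
\mathcal K(x,z)=\sum_{S\subset J}\Delta_S(x_S,z_S)\prod_{i\in J\setminus S}Q(x_i,z_i),
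\]
where $\Delta_\emptyset=1$ and the matrices $\Delta_S$, indexed by injective tuples, satisfy
\[
\|\Delta_S\|\le\Bigl(\Lambda\sqrt{(j+|W|)/n}\Bigr)^{|S|}.
\]
\end{lemma}

\begin{proof}
Let $I(S)$ be the indicator that the strands of $S$ have their paths in $\mathcal A$ and do not meet each other. Put $I'(S)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}I(S')$, so that $I(J)=\sum_{S\subset J}I'(S)$. The expansion then holds with $\Delta_S=\bbE_{x_S}[I'(S);\text{ the strands end at }z_S]$ if $x_S$ avoids $N$, and $\Delta_S=0$ otherwise.

We have $|I'(S)|\le2^{|S|}$, and $I'(S)=0$ as soon as one strand of $S$ avoids $W$ and meets no other strand of $S$. Therefore
\[
|\Delta_S|\le2^{|S|}\sum_{S_1\sqcup S_2=S}Q_W^{\otimes S_1}\otimes\mathcal M_{S_2}.
\]
Here $Q_W(x,z)$ is the probability of going from $x\notin N$ to $z$ through $W$, and $\mathcal M_{S_2}(x,z)$ is the probability that the strands of $S_2$ go from $x$ to $z$ and that each meets another one.

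If $x$ or $z$ is in $W$, we use $Q_W\le Q\le C\tau/n$. Otherwise some jump lands on a position of $W$ which is visited later. Lemma \ref{lem:one}(i), used before and after this jump, gives $Q_W\le C\tau^2|W|/n^2$. So $\|Q_W\|\le C\tau^2\sqrt{|W|/n}$.

To bound $\mathcal M_{S_2}$, perform simultaneous jumps one after the other. Call a jump a \emph{collision} if it lands on an occupied position which is visited later. As $z$ is injective, all meetings occur at such positions. If $r\ge2$ strands gather at a position before its next visit, they produce $r-1\ge r/2$ collisions. So on our event there are at least $|S_2|/2$ collisions.

Give strand $i$ the value $C_1\psi(s)/n$ if its next jump is at time $s$. If it will not jump again, give it the value $1$ when it is at $z_i$, and $0$ otherwise. Multiply these values together, and by $\delta n/j\ge1$ for each collision so far. For a large constant $C_1$ this is a supermartingale: by \eqref{eq:drift}, a jump at time $s$ replaces the factor $C_1\psi(s)/n$ by one of mean at most
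\[
\frac1{n-1}+\Bigl(1-\frac\kappa4+2\delta\Bigr)\frac{C_1\psi(s)}n .
\]
Hence $\mathcal M_{S_2}(x,z)\le(C_1e^{\kappa\tau}/n)^{|S_2|}(j/\delta n)^{|S_2|/2}$, and $\|\mathcal M_{S_2}\|\le(\Lambda\sqrt{j/n})^{|S_2|}$.
\end{proof}

\section{The symmetric group}\label{sec:group}

\subsection{Representations and harmonic functions}

We use the following standard facts, for which we refer to \cite{M}. A signed measure $\nu$ with density $f=n!\,\nu$ satisfies $\|f\|_2^2=\sum_{\lambda\vdash n}d_\lambda\|\widehat\nu(\lambda)\|^2$. The \emph{level} of $\lambda$ is $n-\lambda_1$, and $f_j$ is the component of $f$ of level $j$. If $\lambda$ has level $j$ and $\lambda^*=(\lambda_2,\lambda_3,\dots)$, then $d_\lambda\le\binom njd_{\lambda^*}$. Multiplication by the sign exchanges $\lambda$ and its conjugate $\lambda'$.

The sum of all transpositions acts on $\lambda$ as the sum of the contents of its boxes, and the eigenvalues of a Jucys--Murphy element are contents of boxes. In particular, if $x\notin T\subset[n]$,
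\begin{equation}\label{eq:JM}
\sum_{y\notin T}(x\,y)\quad\text{has operator norm at most }\max(\lambda_1,\lambda_1')\text{ on }\lambda .
\end{equation}

Let $\Omega_j$ be the set of injective $j$-tuples of $[n]$. By Young's rule, $\bbR^{\Omega_j}$ contains only levels at most $j$, and each $\lambda$ of level $j$ has multiplicity $d_{\lambda^*}$. Let $\partial_i:\bbR^{\Omega_j}\to\bbR^{\Omega_{j-1}}$ be the sum over the $i$-th coordinate. Let $H_j=\bigcap_i\ker\partial_i$ be the space of \emph{harmonic} functions, and $P_j$ the orthogonal projection on $H_j$. It commutes with $\Sn$, and it kills every function which is independent of one coordinate. We set $\nu^{(j)}(x,y)=\nu(\{\sigma:\sigma x=y\})$ for $x,y\in\Omega_j$.

\begin{lemma}\label{lem:harm}
(i) We have $\|f_j\|_2^2\le\binom nj\|P_j\nu^{(j)}P_j\|^2$.

(ii) For fixed $j$ and large $n$, $H_j$ is exactly the part of level $j$ of $\bbR^{\Omega_j}$. If $g:[n]^j\to\bbR$ has sum zero along each coordinate, its restriction to $\Omega_j$ is at distance $O(n^{-1/2})\|g\|$ from $H_j$.
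\end{lemma}

\begin{proof}
As $\bbR^{\Omega_{j-1}}$ has no part of level $j$, that part of $\bbR^{\Omega_j}$ lies in $H_j$. So $\|P_j\nu^{(j)}P_j\|^2\ge\sum_{\lambda_1=n-j}d_{\lambda^*}\|\widehat\nu(\lambda)\|^2$, which gives (i).

Sort the transpositions of $[n]$ by the number of entries of the tuple that they move. This shows that $\sum_i\partial_i^*\partial_i$ equals the sum of all transpositions, minus $\binom{n-j}2$, plus an operator of norm $O_j(1)$. On the part of level $k$, it is therefore $(j-k)n+O_j(1)$. This proves the first claim of (ii), and also $\|h-P_jh\|^2\le\frac2n\sum_i\|\partial_ih\|^2$ for all $h$. If $h$ is the restriction of $g$, then $-\partial_ih$ is a sum of $j-1$ restrictions of $g$ to diagonals, so $\|\partial_ih\|\le j\|g\|$.
\end{proof}

\subsection{Products of transpositions which fix many points}

Fix $\ell_1,\dots,\ell_r\in[m]$. A \emph{rule of order $k$} for a sequence $p\in[m]^r$ selects $k$ times $s$ and prescribes, for each of them, $p_s$ as a function of $p_1,\dots,p_{s-1}$. A uniform sequence obeys such a rule with probability $m^{-k}$.

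\begin{lemma}\label{lem:code}\textbf{(Encoding lemma)}
Let $F\subset[m]$ and $k=|F|$. There is a family of at most $20^k\binom rk$ rules of order $k$, one of which is obeyed by every $p$ such that:
\begin{itemize}
\item the product $(\ell_r\,p_r)\cdots(\ell_1\,p_1)$ fixes each point of $F$;
\item in the multigraph with edges $\{\ell_s,p_s\}$, each connected component $A$ contained in $F$ has at least $2|A|$ edges.
\end{itemize}
This remains true if we insert in the product transpositions of points outside $F$, chosen as given functions of the past. The second condition is automatic if each point of $F$ occurs at least twice among the $\ell_s$.
\end{lemma}

\begin{proof}
Start from the singletons of $F$ and one class $[m]\setminus F$, whose size we declare infinite. Merge classes by adding the edges in decreasing order of time. Suppose that edge $s$ merges a class $A\subset F$ with a class at least as large. Let $\pi$ and $\pi^+=(\ell_s\,p_s)\pi$ be the partial products just before and just after step $s$. The set $A$ is stable under the whole product and under all factors after step $s$, hence under $\pi^+$. So step $s$ splits a cycle of $\pi$, and one piece has length $i\le|A|$. This means that $p_s=\pi^{i}(\ell_s)$ or $p_s=\pi^{-i}(\ell_s)$.

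The number of merging edges is $k$ minus the number of components contained in $F$. Such a component $A$ has $|A|-1$ merging edges. It also has $|A|-1$ edges which join two components when edges are added in increasing order of time. So it has an edge $s$ of neither kind, and we select one. Then $p_s$ is, for some $i\le|A|$, the $i$-th smallest element of the component of $\ell_s$ formed by the edges before $s$.

We have obtained $k$ times, each with one of three kinds of prescription and an integer $i$. By induction, the integers used to build a class of size $d$ inside $F$ have product at most $2^{d-1}/d$. Indeed, for $d\le d'$,
\[
d\cdot\frac{2^{d-1}}d\cdot\frac{2^{d'-1}}{d'}\le\frac{2^{d+d'-1}}{d+d'} .
\]
Each maximal such class uses one more integer, at most $d$. So the product of all $k$ integers is at most $2^k$. There are at most $4^k(\sum_ii^{-2})^k$ such $k$-tuples, and $3\cdot4\cdot\pi^2/6<20$.
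\end{proof}

Call a law $\bbP^*$ of $(R_1,\dots,R_t)$ \emph{rigged} if at most $n$ given steps are functions of the past and the others are uniform given the past. Let $X'$ be an independent copy of $X$. We apply the lemma to the $2t$ factors of $X'^{-1}X$, and note that $20^k\binom{2t}k=e^{o(t)}$ uniformly in $k\le n$. For $F\subset[n]\setminus N$ and any function $w\ge0$ of $(R_s)$, we get
\begin{equation}\label{eq:coll}
\bbE\bigl[w\,;\,X=X'\text{ on }F\bigr]\le e^{o(t)}\,n^{-|F|}\sup_{\bbP^*\text{ rigged}}\bbE^*[w].
\end{equation}

\section{Proof of Theorems \ref{thm:dist} and \ref{thm:law}}\label{sec:proof}

We fix a sequence $L=L(n)$ with $\tau\to\infty$. It is enough to argue along subsequences, so we assume that $a,b,v$ converge in $[0,\infty]$. Until the end of Subsection \ref{sub:back}, $b$ and $v$ are bounded, and constants may depend on their bounds. In particular $u\le C/\theta$. By Lemma \ref{lem:one},
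\begin{equation}\label{eq:small}
\max|B|\to0\qquad\text{and}\qquad v\le Cn\theta^2\tau^2 .
\end{equation}

\subsection{Removing the untouched cards}

If $n\le\theta^{-5/2}$, we declare all times \emph{counted}. Otherwise, all times are counted except the visits to $N_1$. In this second case $u\le Cn^{2/5}$, and $|N_1|\le Cn^{9/10}\log n$ by Lemma \ref{lem:once}. In both cases,
\[
\theta':=(1-1/n)^{\#\{\text{counted times}\}}=\theta(1+o(1)).
\]
Let $\nu$ be the law of $X$ restricted to the event that every position of $N$ is picked by the right hand at a counted time, and let $f=n!\,\nu$. This event differs from the event that all cards are touched with probability at most $u(\theta'-\theta)=o(1)$. The purpose of the uncounted times is to discard isolated transpositions between $N_1$ and $N$, which are rare but can dominate the $L^2$ norm.

For $T\subset N$, put $T_s=T$ if $s$ is counted, and $T_s=\emptyset$ otherwise. Let $\nu_T$ be the law of $X$ restricted to $\{R_s\notin T_s\text{ for all }s\}$. Then
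\begin{equation}\label{eq:IE}
\nu=\sum_{T\subset N}(-1)^{|T|}\nu_T .
\end{equation}
The next three subsections prove the following.

\begin{prop}\label{prop:main}
We have $\|f-e^{-b}e^{Y-v/2}\|_1\to0$.
\end{prop}

\subsection{Bounding the error: a long row or a long column}

We treat rows and columns together, with a parameter $\eta\in\{0,2\}$. Put $\tilde\nu=\nu$ if $\eta=0$, and $\tilde\nu=(-1)^t\sgn\cdot\,\nu$ if $\eta=2$. Let $\tilde f=n!\,\tilde\nu$.

\begin{lemma}\label{lem:strand}\textbf{(Strand expansion)}
For $1\le j\le\delta n$,
\begin{equation}\label{eq:level}
\|\tilde f_j\|_2\le\theta^{\eta}\bigl(Cj^{-1/2}+C\theta^{1/16}\bigr)^j+n^{-2\delta n}.
\end{equation}
If $\eta=2$, then $\tilde f_0\to0$. Moreover, for each fixed $j\ge0$, with $B^{\otimes j}$ restricted to $\Omega_j\times\Omega_j$,
\begin{equation}\label{eq:fixed}
\bigl\|P_j\nu^{(j)}P_j-e^{-b}n^{-j}P_jB^{\otimes j}P_j\bigr\|=o(n^{-j/2}).
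\end{equation}
\end{lemma}

\begin{proof}
Let $j\ge1$; the case $j=0$ is treated at the end. We put
\[
q=j/n,\qquad \varepsilon=\sqrt{(j+u)/n}\le C\theta^{-1/2}\sqrt q .
\]

\medskip\noindent\emph{Step 1: strands.}
Given $T$, let $S_s$ be the matrix of $\sum_{R\notin T_s}(L_s\,R)-\eta$ on $\Omega_j$. By \eqref{eq:IE},
\[
\tilde\nu^{(j)}=n^{-t}\sum_T(-1)^{|T|}S_1\cdots S_t .
\]
Define
\[
S'_s(x,y)=S_s(x,y)-\sum_{i=1}^j\one\{y_i=L_s,\ y_{i'}=x_{i'}\text{ for all }i'\ne i\}.
\]
The $i$-th subtracted term does not depend on $x_i$, so $P_jS_s=P_jS_s'$. As $P_j$ commutes with every $S_s$, induction gives $P_jS_1\cdots S_t=P_jS_1'\cdots S_t'$.

We read $S_1'\cdots S_t'(x,y)$ as a sum over weighted \emph{histories} of $j$ strands. Strand $i$ starts at $x_i$ and carries the label $i$. Let $O$ be the set of occupied positions just before time $s$, and $m_s=n-\eta-|T_s\cup O|$. The entries of $S'_s$ allow the following.
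\begin{itemize}
\item If $L_s\notin O$, either nothing happens (weight $m_s$), or one strand located in $T_s$ \emph{leaks} to $L_s$ (weight $-1$).
\item If strand $i$ is at $L_s$, either it \emph{jumps} to a position outside $T_s\cup O$ (weight $1$), or it \emph{stays} and exchanges labels with a \emph{partner}. The partner is another strand not located in $T_s$ (weight $1$), or strand $i$ itself (weight $-\eta$).
\end{itemize}
Leaks, jumps and stays are the \emph{actions} of a strand. Being a partner is not an action. Let $z_i$ be the final position of strand $i$. Let $\pi\in\mathfrak S_j$ be the product, in the order of time, of the transpositions (strand, partner) of all the stays. The history contributes to the entry $(x,y)$ with $y=z\circ\pi$.

\medskip\noindent\emph{Step 2: two reductions.}
A strand is \emph{frozen} if it starts in $N$ and never moves. Suppose that a frozen strand, located at $w$, is never a partner at a counted time. Adding $w$ to $T$, or removing it, then keeps the history and its weight and changes the sign $(-1)^{|T|}$. Doing so for the smallest such $w$ is an involution. We may therefore keep only the histories in which every frozen strand is the partner of a stay at a counted time. We call the first such stay its \emph{witness}. The position of a frozen strand is now outside $T$.

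Next we discard the terms with $|T|>6\delta n$. They exist only if $u>6\delta n$, in which case all times are counted and $\theta\le C/n$. The absolute row sums of $S'_s$ are at most $n-|T|+j+2$. So these terms contribute at most $2^n\theta^{4\delta n}\le n^{-3\delta n}$ to each absolute row sum. Their norm is at most $n^{j/2-3\delta n}$, which by Lemma \ref{lem:harm}(i) accounts for the last term of \eqref{eq:level}. From now on $n/2\le m_s\le n-1$.

We factor out $\prod_s(m_s/n)$, so that the weight of an action at time $s$ is divided by $m_s$. A jump into $T$, which can only occur at an uncounted time, is called an \emph{entry}. We split every other jump into a \emph{regular} jump, of weight $\frac1{n-1}$, and an \emph{irregular} jump, of weight $\frac1{m_s}-\frac1{n-1}$. The absolute weights are at most
\begin{equation}\label{eq:weights}
\frac{\min(16\delta,4\varepsilon^2)}{n-1}\ \text{ (irregular jump)},\qquad
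\frac2n\ \text{ (entry or leak)},\qquad
\frac4n\ \text{ (stay with a given partner)}.
\end{equation}

\medskip\noindent\emph{Step 3: the plain strands.}
A strand is \emph{plain} if it starts outside $N$ and makes only regular jumps. Let $D$ be the set of the other strands. Let $\omega$ record their starting points and actions, without the partners, and let $|\omega|$ be the number of these actions.

Fix $T$, $D$, $\omega$ and the partners. This determines $\pi$ and all the $m_s$, as plain strands are never in $T$. The plain strands are then weighted as independent free strands which must not meet each other. They must also avoid $T$, not meet a strand of $D$, and not jump at the time of a leak. These three conditions hold for any path which avoids the union $W$ of $T$ and of the positions occurring in $\omega$. We have $|W|\le u+j+|\omega|$.

Apply Lemma \ref{lem:decouple}, and replace each factor $Q(x_i,z_i)$ in its expansion by $(\Pi Q\Pi)(x_i,z_i)$. This changes our matrix by a sum of functions of $(x,y)$, each independent of one coordinate. They disappear on multiplying by $P_j$ on both sides. We have $\|\Pi Q\Pi\|=\theta^{-1}\sqrt{v/n}$ and $\sqrt{(j+|W|)/n}\le C\varepsilon e^{\delta|\omega|/j}$. So the modified matrix of the plain strands has norm at most
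\[
\rho^{\,j-|D|}e^{\delta|\omega|},\qquad\text{where }\rho=\theta^{-1}\sqrt{v/n}+\Lambda\varepsilon .
\]
Let $A_D$ be the sum of all the modified terms with a given $D$. Up to the discarded terms, $P_j\tilde\nu^{(j)}P_j=\sum_DP_jA_DP_j$. We are going to prove that
\begin{equation}\label{eq:AD}
\|A_D\|\le C^j\,\theta^{j+\eta}\,\rho^{\,j-|D|}\bigl(\Lambda\theta^{-7/8}\sqrt q\bigr)^{|D|}.
\end{equation}

We take absolute values, use \eqref{eq:weights}, and sum over $T$ first. The positions of $T$ which are occupied at some time are determined by $\omega$. If $T''$ is the rest of $T$, then $\prod_s(m_s/n)\le\theta^{j+\eta}\theta'^{|T''|}$, and $\sum_{T''}\theta'^{|T''|}\le e^{u\theta'}\le C$. So the factor $\prod_s(m_s/n)$ and the plain strands, summed over $T$, are dominated by a non-negative matrix $k_\omega(x_{D^c},z_{D^c})$ which does not depend on the partners and satisfies
\begin{equation}\label{eq:komega}
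\|k_\omega\|\le C\,\theta^{j+\eta}\rho^{\,j-|D|}e^{\delta|\omega|}.
\end{equation}

\medskip\noindent\emph{Step 4: the other strands.}
A \emph{move} is an action other than a stay. A strand of $D$ which is not frozen is called
\begin{itemize}
\item \emph{diffuse} if its last action is a move, and this move is its \emph{ending};
\item \emph{special} if its last action is a witness and its previous action is a move, and these two actions are its \emph{ending};
\item \emph{pinned} otherwise; its last action is then a stay, and it has no ending.
\end{itemize}
The \emph{stem} is $\omega$ without the endings. The witness of a frozen strand is of one of four kinds:
\begin{enumerate}
\item[(W1)] it is not the last action of its strand;
\item[(W2)] it is the last action of a pinned strand, whose previous action is a stay;
\item[(W3)] it is the last action of a special strand;
\item[(W4)] it is the only action of a pinned strand.
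\end{enumerate}
In case (W4) a visit to $N_1$ is counted, so $n\le\theta^{-5/2}$.

The \emph{pattern} of a history records, for each strand of $D$, its type, whether it starts in $N$, the kind of move in its ending, and the kind of its witness. There are at most $C^j$ patterns, and we fix one.

Given the stem, the ending of strand $i$ is determined by $z_i$. Indeed, a jump occurs at the first visit after the stem of the strand. A leak occurs at the last visit to $z_i$ if the strand is diffuse, and at the one before if it is special. By \eqref{eq:weights}, the weight $h_i(z_i)$ of this move satisfies
\begin{equation}\label{eq:ending}
\|h_i\|\le Cn^{-1/2},\qquad\text{and}\quad\|h_i\|\le C\varepsilon n^{-1/2}\ \text{ for an irregular jump or an entry.}
\end{equation}

\medskip\noindent\emph{Step 5: summing over partners.}
Fix $x_D$, the stem, and the frozen partner of the last stay of each special strand. Summing over this partner will turn the weight $4/n$ of that stay into $4q$. Let $F$ be the set of pinned strands and $r$ the number of stays in the stem. We give each of these $r$ stays the weight $4q$, and average over their partners $p\in[j]^r$.

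Put $h(x_{D^c},z)=k_\omega(x_{D^c},z_{D^c})\prod_ih_i(z_i)$, where $\omega$ is determined by the stem and $z$. This function is supported on injective tuples $z$ whose frozen and pinned coordinates are prescribed by the stem. We need the norm of
\[
\Xi(x_{D^c},y)=j^{-r}\sum_{p}\sum_zh(x_{D^c},z)\,\one\{y=z\circ\pi(p,z)\}.
\]
The permutation $\pi$ depends on $z$ only through the times of the last stays of the special strands. These stays transpose disjoint pairs of strands outside $F$. Let $\iota$ record, for each such pair, how many of the $r$ other transpositions touch it before that stay, and how many after. These numbers add up to at most $2r$, so $\iota$ takes at most $2^{2r+j}$ values. As disjoint transpositions commute, $\pi=\pi_\iota(p)$ depends only on $p$ and $\iota$. Hence $\Xi\le\sum_\iota\Xi_\iota$, where
\[
\Xi_\iota(x_{D^c},y)=j^{-r}\sum_{p\text{ compatible with }\iota}h\bigl(x_{D^c},y\circ\pi_\iota(p)^{-1}\bigr).
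\]
Each term of this sum has norm $\|h\|$. Since $z_F$ is prescribed, the terms $p$ and $p'$ have disjoint supports unless $\pi_\iota(p)\pi_\iota(p')^{-1}$ fixes each point of $F$. In this product of $2r$ steps, each point of $F$ occurs at least twice as the staying strand. The extra transpositions avoid $F$, and $\iota$ tells from the past when to insert them. Lemma \ref{lem:code} therefore gives $\|\Xi_\iota\|^2\le20^{|F|}4^rj^{-|F|}\|h\|^2$, and so
\begin{equation}\label{eq:partners}
\|\Xi\|\le C^j\,8^r\,j^{-|F|/2}\,\|h\|.
\end{equation}

\medskip\noindent\emph{Step 6: summing over stems.}
We sum over stems by the triangle inequality, dropping all constraints between strands. To absorb the factors in \eqref{eq:komega} and \eqref{eq:partners}, a stay now has weight $32q$, and each action gets a factor $e^\delta$. Let us also give a \emph{bonus} factor, which is at least $1$, to some actions: $\delta/q$ to a stay, and $\max(1,\delta/\varepsilon^2)$ to an irregular jump or an entry.

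We claim that, even with the bonuses, the total weight of all finite sequences of actions of one strand, from a given starting point, is at most $\Lambda$. Let $\Phi(s)$ be this total, including the empty sequence, for a strand which is at $L_s$ just before time $s$. We show that $\Phi(s)\le C_1\psi(s)$ by backward induction on $s$.

At time $s$, the irregular jumps, the stay and the entries have total weights at most $16\delta e^\delta$, $32\delta e^\delta$ and $2\delta e^\delta$. For the last bound, recall that entries exist only if $u\le Cn^{2/5}$. A strand which is in $T$ after time $s$ has continuations of total weight at most
\[
1+\sum_{s'>s}\frac{2e^\delta}nC_1\psi(s')\le43\,C_1\psi(s).
\]
Using \eqref{eq:drift} for the regular jumps, we obtain
\[
\Phi(s)\le1+e^\delta\Bigl(1+\bigl(1-\tfrac\kappa4+150\delta\bigr)C_1\psi(s)\Bigr)\le C_1\psi(s)
\]
if $C_1$ is large. The bound on continuations also covers a strand which starts in $T$, and the claim follows.

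We apply the claim to the stem of each strand, after setting aside the last stay of each pinned strand, which gives a factor $Cq$. For every stem which occurs with our pattern, the product of the bonuses is at least the product of
\begin{itemize}
\item a factor $\sqrt{\delta/q}$ for each frozen strand of kind (W1) or (W2);
\item a factor $\sqrt\delta/\varepsilon$ for each diffuse strand which starts outside $N$ and ends with a regular jump or a leak.
\end{itemize}
To see this, split the bonus of each stay into two factors $\sqrt{\delta/q}\ge\sqrt\delta/\varepsilon$. The first goes to the frozen strand that this stay witnesses, if any. The second goes to its own strand if that strand is diffuse, or to the frozen strand witnessed by the next stay in case (W2). A diffuse strand of the second item is not plain, so its stem contains a stay, an irregular jump or an entry. In the last two cases, the bonus is also at least $\sqrt\delta/\varepsilon$. Removing the bonuses, we gain the inverses of all these factors.

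\medskip\noindent\emph{Step 7: collecting the factors.}
Our bounds are uniform in $x_D$. Taking the Euclidean norm in $x_D$ thus costs $\sqrt n$ per strand, or $\sqrt u$ for a strand which starts in $N$. Apart from $C^j\theta^{j+\eta}\rho^{j-|D|}\Lambda^{|D|}$, Steps 4 to 6 give the following factors.
\begin{center}
\begin{tabular}{ll}
diffuse strand & $\varepsilon$\\
pinned strand & $\sqrt n\cdot j^{-1/2}\cdot q=\sqrt q$\\
special strand & $\sqrt n\cdot n^{-1/2}\cdot q=q$\\
frozen strand, (W1) or (W2) & $\sqrt{uq}$\\
frozen strand, (W3) or (W4) & $\sqrt u$
\end{tabular}
\end{center}
For a diffuse strand, the factor $\varepsilon$ comes from its starting point in $N$, from \eqref{eq:ending}, or from its bonus.

Both $\varepsilon$ and $\sqrt{uq}$ are at most $C\theta^{-1/2}\sqrt q$. A frozen strand of kind (W3) and its special strand give together $\sqrt u\,q\le C\theta^{-1/2}q$. A frozen strand of kind (W4) and its pinned strand give $\sqrt{uq}\le\sqrt{un}\,q\le C\theta^{-7/4}q$. These pairs are disjoint, so \eqref{eq:AD} is proved.

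Both $\theta\rho$ and $\Lambda\theta^{1/8}\sqrt q$ are at most $Cn^{-1/2}+C\theta^{1/16}\sqrt q$. We sum \eqref{eq:AD} over $D$, and use Lemma \ref{lem:harm}(i) with $\binom nj\le(en/j)^j$. This gives \eqref{eq:level}.

Now fix $j$. The terms with $D\ne\emptyset$, or with $S\neq\emptyset$ in Lemma \ref{lem:decouple}, have norm $O(\theta^{1/16}n^{-j/2})$. What remains is $\gamma_j(B/n\theta)^{\otimes j}$, where
\[
\gamma_j=\sum_{|T|\le6\delta n}(-1)^{|T|}\prod_s\Bigl(1-\frac{j+\eta+|T_s|}n\Bigr).
\]
For $j=0$, the truncation of Step 2 shows that $\tilde f_0=\gamma_0+o(1)$. The terms of $\gamma_j$ with $|T|=k$ add up to at most $\theta^{j+\eta}(u\theta')^k/k!$ in absolute value. In particular $\tilde f_0\to0$ if $\eta=2$.

Let $\eta=0$. If $\tau\le2\log n$, these terms add up to $\theta^j((-b)^k/k!+o(1))$, so $\gamma_j=\theta^j(e^{-b}+o(1))$ by dominated convergence, and \eqref{eq:fixed} follows. If $\tau>2\log n$, then $b\to0$, and $v\to0$ by \eqref{eq:small}. In that case \eqref{eq:fixed} follows from $\gamma_0\to1$ and $|\gamma_j|\le C\theta^j$.
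\end{proof}

\subsection{Bounding the error: the other representations}

Say that $\lambda\vdash n$ is in the \emph{bulk} if $\max(\lambda_1,\lambda'_1)<n-\delta n$.

\begin{lemma}\label{lem:bulk}
The bulk component of $f$ tends to $0$ in $L^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:IE}, it is enough to show that the density of each $\nu_T$ has a bulk component of norm $o(2^{-n})$, uniformly in $T$.

If $u>n/\log n$, then $n\theta\le C\log n$. By \eqref{eq:JM}, the squared norm is at most
\[
2\sum_{j>\delta n}\binom nj^2j!\Bigl(1-\frac jn\Bigr)^{2t}\le2\sum_{j>\delta n}\frac{(n\theta)^{2j}}{j!}\le n^{-\delta n/2}.
\]

Assume now that $u\le n/\log n$, so that $n^u=e^{o(t)}$. We prove a bound $e^{-c_0t}$. Let $\Gamma$ be the graph on $[n]$ formed by the first $t_0=\lfloor t/2\rfloor$ transpositions. We split $\nu_T$ according to the largest component of $\Gamma$.

Let $\mathcal E$ be the event that this component misses more than $\delta n/2$ vertices. On $\mathcal E$, some union of components has size between $\delta n/2$ and $n-\delta n/2$. So $\bbP^*(\mathcal E)\le2^n(1-\delta/2)^{t_0-n}$ for every rigged law. By \eqref{eq:coll} with $F=[n]\setminus N$, the part of $\nu_T$ on $\mathcal E$ has a density of squared $L^2$ norm at most $n!\,\bbP(\mathcal E,X=X')\le e^{-c_0t}$.

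It remains to treat the event that a given set $V$ is a component, where $Z=[n]\setminus V$ has at most $\delta n/2$ elements. There are at most $2^n=e^{o(t)}$ such sets. Put $m=|V|$, and let $\cH$ be the trajectories, up to time $t$, of the cards which start in $Z$. Call a step \emph{internal} if neither hand holds one of these cards.

The data $\cH$ determines which steps are internal, and the transpositions made at the other steps. Let $g_\cH$ be the product of the latter. Given $\cH$, at the internal steps the right hand is independent and uniform over the $m$ positions which hold the cards of $V$. Commuting the other steps to the left, we get
\[
X=g_\cH\,\xi_2\,\xi_1,
\]
where $\xi_1,\xi_2$ are independent semi-random transposition shuffles of $V$. They consist of the internal steps up to $t_0$ and after $t_0$, respectively.

The set $V$ is a component of $\Gamma$ when no edge joins $V$ to $Z$, which depends only on $\cH$, and the graph of $\xi_1$ is connected. Let $\beta_\cH$ be the conditional law of $\xi_2\xi_1$, restricted to this event and to $\{R_s\notin T_s\text{ for all }s\}$. Let $\beta'_\cH$ be its component on the representations of $\mathfrak S_V$ whose first row and first column are shorter than $n-\delta n$. By the branching rule, $\beta_\cH-\beta'_\cH$ has no bulk component in $\Sn$.

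Apply Lemma \ref{lem:code} to $\xi_1'^{-1}\xi_1$, where $\xi_1'$ is an independent copy, with $F$ equal to $V$ minus one point. It shows that the law of $\xi_1$, restricted to connected graphs, has squared Euclidean norm at most $e^{o(t)}/m!$. By \eqref{eq:JM}, each internal step after $t_0$ contracts the retained component by a factor $(n-\delta n)/m\le1-\delta/2$. So
\[
\|\beta'_\cH\|\le e^{o(t)}\,m!^{-1/2}\,w,\qquad w=(1-\delta/2)^{\#\{\text{internal steps after }t_0\}}\le 1 .
\]
The measure $g_\cH\beta'_\cH$ is supported on the permutations which agree with $X$ on $Z$. Using \eqref{eq:coll} with $F=Z\setminus N$, the squared norm that we want is therefore at most
\[
n!\,\bigl\|\bbE[g_\cH\beta'_\cH]\bigr\|^2\le e^{o(t)}n^{|Z|}\,\bbE[w\,;X=X'\text{ on }Z]\le e^{o(t)}\sup_{\bbP^*}\bbE^*[w].
\]

To bound $\bbE^*[w]$, cut time into windows of length $\lfloor n/20\rfloor$. Call a step \emph{rare} if the right hand picks a card of $Z$, or a position visited during the current window. A step which is not rigged is rare with conditional probability at most $1/16$. So, outside an event of probability $e^{-c_0t}$, there are at most $t/12$ rare steps.

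When the left hand holds a card of $Z$, either this is the first step of the window involving that card, or the previous such step was rare. A step involves at most two cards. Hence at most $3t/12+21\tau|Z|\le t/3$ steps are not internal, and at least $t/6$ steps after $t_0$ are internal. This gives $\bbE^*[w]\le e^{-c_0t}$.
\end{proof}

\subsection{Polynomial convergence}

We use two results about a uniform permutation $\sigma$.

The first is due to Hoeffding \cite{H}. For any matrix $A$, the sum $\sum_xA(x,\sigma(x))$ has variance $\|\Pi A\Pi\|^2/(n-1)$, and it is asymptotically normal if $\max|\Pi A\Pi|$ is negligible compared with its standard deviation. With \eqref{eq:small}, this shows that $Y$ is asymptotically $\cN(0,v)$.

The second is the inequality of Carlen, Lieb and Loss \cite{CLL}: for functions $g_x\ge0$,
\begin{equation}\label{eq:CLL}
\bbE\prod_xg_x(\sigma(x))\le\prod_x\Bigl(\frac1n\sum_yg_x(y)^2\Bigr)^{1/2}.
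\end{equation}

Define $e_j(\sigma)$ by $\sum_je_jz^j=\prod_x(1+zB(x,\sigma(x)))$. The rows of $B$ have sum zero and its entries are small. So \eqref{eq:CLL} bounds by $e^{Cv}$ the $L^4$ norm of this product for complex $|z|\le2$, and also that of $e^Y$. By Cauchy's formula,
\begin{equation}\label{eq:ej}
\|e_j\|_4\le C2^{-j}.
\end{equation}

\begin{lemma}\label{lem:poly}
For each fixed $j\ge0$, $\|f_j-e^{-b}e_j\|_2\to0$.
\end{lemma}

\begin{proof}
For $j=0$ this is \eqref{eq:fixed}, so let $j\ge1$. The power sum $\sum_xB(x,\sigma(x))^2$ has mean $v$ and a variance tending to $0$, and the higher power sums tend to $0$ in probability. By Newton's identities, $e_j$ is asymptotically distributed as the coefficient of $z^j$ in $e^{zG-z^2v/2}$, with $G\sim\cN(0,v)$. This Hermite polynomial has second moment $v^j/j!$. By \eqref{eq:ej}, $\|e_j\|_2^2=v^j/j!+o(1)$.

The matrix $B^{\otimes j}$ on $[n]^j\times[n]^j$ has squared norm $(nv)^j$. The tuples with a repeated entry contribute $O(n^j\max|B|^2)=o(n^j)$. Applying Lemma \ref{lem:harm}(ii) to its rows and to its columns, we get $\|P_jB^{\otimes j}P_j\|^2=(nv)^j+o(n^j)$. Then Lemma \ref{lem:harm} and \eqref{eq:fixed} give
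\[
\|f_j\|_2^2\le e^{-2b}\frac{v^j}{j!}+o(1),\qquad
\bbE_{U_n}[f_je_j]=\frac1{j!}\bigl\langle P_j\nu^{(j)}P_j,B^{\otimes j}\bigr\rangle=e^{-b}\frac{v^j}{j!}+o(1).
\]
Expanding the square concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemmas \ref{lem:strand} and \ref{lem:bulk}, $\limsup_n\|f-\sum_{j\le J}f_j\|_2\to0$ as $J\to\infty$. With Lemma \ref{lem:poly} and \eqref{eq:ej}, we obtain
\[
\Bigl\|f-e^{-b}\prod_x\bigl(1+B(x,\sigma(x))\bigr)\Bigr\|_2\to0 .
\]
By the estimates on the power sums, the product minus $e^{Y-v/2}$ tends to $0$ in probability. Both are bounded in $L^4$, so the difference tends to $0$ in $L^1$.
\end{proof}

\subsection{Putting back the untouched cards}\label{sub:back}

\begin{proof}[Proof of Theorem \ref{thm:law}]
For $T\subset N$ of size $k$, let $U^T$ be the uniform law on the permutations which fix each point of $T$. The approximation in the theorem is the density of
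\begin{equation}\label{eq:mix}
\sum_{T\subset N}\theta^{k}\,\frac{n^k(n-k)!}{n!}\,e^{-b}e^{Y-v/2}\,U^T .
\end{equation}
The fraction is at most $e^k$. Inequality \eqref{eq:CLL} on $[n]\setminus T$, together with $(\frac n{n-k})^{n-k}\le e^k$, gives $\bbE_{U^T}[e^{2Y}]\le C^{k+1}$. So the sets of size $k$ have total mass at most $C(Cb)^k/k!$ in \eqref{eq:mix}. Likewise, there are $k$ untouched cards with probability at most $b^k/k!$.

It is thus enough to prove, for fixed $k$, that the law of $X$ restricted to the event that $T$ is the set of untouched cards equals
\begin{equation}\label{eq:piece}
\theta^k\bigl(e^{-b}e^{Y-v/2}\,U^T+o(1)\bigr),
\end{equation}
with the error measured in total variation. By symmetry, the error depends only on $k$. For $k=0$ this is Proposition \ref{prop:main}. If $\tau>2\log n$, then $b\to0$ and nothing more is needed, so let $\tau\le2\log n$.

The set $T$ is untouched with probability $(1-k/n)^t\sim\theta^k$. Given this, $X$ is the shuffle of $[n]\setminus T$ with the same $L$. We mark its parameters by an exponent $T$, and extend its matrices by zero. We have $\theta^T\sim\theta$ and $b^T=b+o(1)$.

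A free strand never leaves $T$, so $Q^T\ge Q$ outside the columns of $T$. Each row of $|Q^T-Q|$ therefore has sum $2Q(x,T)=O(\tau/n)$, and its entries are $O(\tau/n)$. Hence $\|Q^T-Q\|=O(\tau/\sqrt n)$. Centring $Q^T$ on $[n]\setminus T$ instead of $[n]$ changes the entries by $O(\tau/n)$ on $2k$ lines, and by $O(\tau/n^2)$ elsewhere. As $\theta\tau\to0$, we conclude that
\[
\|B^T-B\|^2=o(n),\qquad v^T=v+o(1).
\]
Under $U^T$, the variable $Y-Y^T$ has mean $O(\max|B|)$ and a variance tending to $0$. Both $e^Y$ and $e^{Y^T}$ are bounded in $L^2(U^T)$, so $e^{Y-v/2}-e^{Y^T-v^T/2}\to0$ in $L^1(U^T)$. Proposition \ref{prop:main} for the deck $[n]\setminus T$ now gives \eqref{eq:piece}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{lemma}\label{lem:lower}
If $b\to\infty$ or $v\to\infty$, then $\dvt(\mu_L,U_n)\to1$.
\end{lemma}

\begin{proof}
The number of untouched cards has mean $b$ and variance at most $b$. So if $b\to\infty$, the number of fixed points separates the two laws.

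Let $b$ be bounded and $v\to\infty$. Under $U_n$, $Y$ has mean $0$ and variance $nv/(n-1)$. Under $\mu_L$, its mean is $\langle K,B\rangle=v+\theta\sum_{x\in N}B(x,x)=v+o(1)$. By Chebyshev's inequality, it is enough to show that $\Var Y(X)\le Cv$.

Let $X_s$ be the permutation at time $s$, and $B_s(x,\cdot)=K_{s+1}\cdots K_tB(x,\cdot)$. Then $\sum_xB_s(x,X_s(x))$ is a martingale which ends at $Y(X)$. Put $v_x=\frac1n\sum_yB(x,y)^2$, so that $\sum_xv_x=v$. Lemma \ref{lem:one} gives
\begin{gather*}
\|B_s(x,\cdot)\|^2\le(1-\tfrac1n)^{2(t-s)}nv_x,\qquad\sum_sB_s(x,L_s)^2\le nv_x,\\
\bbP(X_{s-1}(x)=z)\le\frac Cn+(1-\tfrac1n)^{s-1}\one\{z=x,\ x\text{ is not visited before time }s\}.
\end{gather*}
Let $\ell_s$ and $r_s$ be the cards in the left and right hands at time $s$. Up to a predictable term, the increment of the martingale is $B_s(\ell_s,R_s)+B_s(r_s,L_s)-B_s(r_s,R_s)$. So
\[
\Var Y(X)\le3\sum_s\bbE\bigl[B_s(\ell_s,R_s)^2+B_s(r_s,L_s)^2+B_s(r_s,R_s)^2\bigr].
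\]
By the estimates above, the first two terms contribute at most $Cv$. The third contributes at most a constant times
\[
v+\sum_x\sum_s\tfrac1n(1-\tfrac1n)^{s-1}B_s(x,x)^2\,\one\{x\text{ is not visited before time }s\}.
\]
If $s$ is the first visit to $x$, then $\frac1nB_s(x,x)^2\le v_x$. If $x$ is visited after $s$, then Jensen's inequality and Lemma \ref{lem:one}(ii) for $(L_{s+1},\dots,L_t)$ give $B_s(x,x)^2\le Cv_x$. Finally, the positions of $N$ contribute at most $u\max|B|^2\le Cb\theta\tau^2=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
The function $\Psi$ extends continuously to $[0,1]\times[0,\infty]^2$, with value $1$ when $b$ or $v$ is infinite. By Lemma \ref{lem:lower}, we may assume that $a,b,v$ have finite limits, which we denote by the same letters.

For $|T|$ fixed, Hoeffding's theorem and \eqref{eq:small} show that $Y$ converges in law to $\cN(0,v)$ under $U^T$ as well. So for real $\xi$,
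\[
\bbE_{U_n}\Bigl[\binom{\Fix_N}ke^{i\xi Y}\Bigr]\longrightarrow\frac{a^k}{k!}e^{-\xi^2v/2},
\]
and the left side is at most $1/k!$ in modulus. Hence $(\Fix_N,Y)$ converges under $U_n$ to a pair $(P,G)$ of independent $\Poiss(a)$ and $\cN(0,v)$ variables. By Theorem \ref{thm:law},
\[
1-\dvt(\mu_L,U_n)=\bbE_{U_n}\min(1,n!\,\mu_L)\longrightarrow\bbE\min\bigl(1,\,e^{-b}(1+b/a)^Pe^{G-v/2}\bigr),
\]
where $(1+b/a)^P=1$ if $a=0$. The right side is the overlap of the two laws which define $\Psi$, that is, $1-\Psi(a,b,v)$.
\end{proof}

\section{Proof of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:watch}]
Here $n\theta^2\to e^{-2c}$. The variable $u$ has mean $n\theta\to\infty$ and variance at most $n\theta$, so $b\to e^{-2c}$ in probability.

Since $\Pi M\Pi=\Pi K\Pi/\theta$, averaging Lemma \ref{lem:one}(iii) over each $L_s$ gives
\[
\bbE\|\Pi M\Pi\|^2=(n-1)\Bigl(1-\frac1{n-1}\Bigr)^t\le n\theta=\bbE u .
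\]
On the other hand, as $M=Q+I_N$,
\[
\|\Pi M\Pi\|^2=\|\Pi Q\Pi\|^2+\|\Pi I_N\Pi\|^2+2\sum_{x\in N}(\Pi Q\Pi)(x,x)\ge\|\Pi Q\Pi\|^2+u-\frac{C\tau u}n .
\]
So $\bbE v=n\theta^2\,\bbE\|\Pi Q\Pi\|^2\le C\tau\theta\to0$.

By \eqref{eq:piece}, with high probability $\mu_L$ is within $o(1)$ of the following law: fix a $\Poiss(e^{-2c})$ number of uniformly chosen points of $N$ (all of them if there are too few), and permute the other points of $[n]$ uniformly.

Given $L_1,\dots,L_k$, the set $N$ is an exchangeable subset of $N'=[n]\setminus\{L_1,\dots,L_k\}$. After averaging, we may therefore replace $N$ by $N'$ in this description. The density of the resulting law depends only on $\Fix_{N'}$, so its distance to $U_n$ is the distance between the two laws of $\Fix_{N'}$. As $|N'|/n\to e^{-\gamma}$ in probability, these converge to $\Poiss(e^{-\gamma}+e^{-2c})$ and $\Poiss(e^{-\gamma})$.
\end{proof}

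\begin{proof}[Proof of Corollary \ref{cor:worst}]
Uniformly in $L$, we have $b=ae^{-c}+o(1)$, and $v\to0$ by \eqref{eq:small}. So the distance is $\dvt(\Poiss(a(1+e^{-c})),\Poiss(a))+o(1)$. By thinning, this expression is non-decreasing in $a\in[0,1]$. A constant $L$ has $a\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mixed}]
We have $a\to0$ and $b\to e^{-c}$. Put $m=n-\lfloor\sqrt n\rfloor$ and $\alpha=n/(n-1)$. A free strand started at $x\le m$ makes on average $\alpha^{s-x}$ jumps up to time $s$, for $x\le s\le m$, and it does not jump after time $m$. By Lemma \ref{lem:one}(i),
\[
(n-1)Q(x,y)=\alpha^{m-x}-\alpha^{y-x}\one\{x\le y\le m\}.
\]
So $nQ$, rescaled to $[0,1]^2$, converges boundedly almost everywhere to $g(x,y)=e^{1-x}-e^{y-x}\one_{x\le y}$. This kernel has row means $1$ and column means $e-e^y$. Hence
\[
\|\Pi Q\Pi\|^2\longrightarrow\iint g^2-\int_0^1(e-e^y)^2\,dy
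=\int_0^1\Bigl(e^{1-y}-1-\frac{(e-e^y)^2}2\Bigr)dy=\frac{e^2-7}4 .
\]
Since $v=n\theta^2\|\Pi Q\Pi\|^2$ and $n\theta^2\to e^{-2c}$, Theorem \ref{thm:dist} gives the result.
\end{proof}

\end{document}
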